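\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm,geometry}

\newcommand{\AP}{\overline{\mathcal{AP}}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Pt}{\widetilde{P}}
\newcommand{\Eb}{\overline{E}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\lex}{lex}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{fact}{Fact}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}

\begin{document}

\title{Alexeev's compactification of $A_g$ is disconnected for large $g$}
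\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Alexeev's moduli space of stable semiabelic pairs, which compactifies the moduli space of principally polarized abelian varieties of dimension $g$, is disconnected for every sufficiently large $g$. This answers, for abelian varieties, the connectedness question that Alexeev asked when he constructed the space. We build lattice-periodic unimodular triangulations that admit no bistellar flip, and we show that the degenerate pairs they define are rigid. The number of isolated points obtained in this way is doubly exponential in $g$. The results hold in every characteristic and for polarizations of every degree.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the connectedness of the modular compactification of the moduli space $A_g$ of principally polarized abelian varieties. Recall that a point of $A_g$ can be regarded as a torsor $P$ under an abelian variety $G$, together with a theta divisor $\Theta\subset P$. In \cite{Ale02} Alexeev allowed $G$ to be semiabelian and $P$ to be singular, and he proved that the resulting \emph{stable semiabelic pairs} form a proper stack $\AP_g$. More generally, he constructed a proper stack $\AP_{g,d}$ for divisors of degree $d$, with $\AP_{g,1}=\AP_g$. It parameterizes all pairs that have the numerical type of an abelian pair, whether or not they are smoothable.

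The strata of $\AP_g$ are indexed by the $\ZZ^g$-periodic polyhedral decompositions of $\RR^g$, and the closure of $A_g$ meets only the strata of Delaunay decompositions. According to \cite{Ale01}, the stack is irreducible for $g\le 3$, and for $g=4$ it has one extra irreducible component, which meets the main one. It is therefore connected for $g\le4$. In \cite[Section~6]{Ale02} Alexeev asked whether his moduli spaces are always connected once the numerical type is fixed, and he related the question to the generalized Baues problem. We show that for $\AP_{g,d}$ the answer is negative.

\begin{theorem*}
Let $g\ge 2^{128}$ and $d\ge1$. Over every algebraically closed field, $\AP_{g,d}$ contains a totally degenerate pair with no nontrivial deformations. This pair is an open and closed point, so $\AP_{g,d}$ is disconnected.
\end{theorem*}

This is Corollary~\ref{cor:disconnected}. The pair is not only non-smoothable: no chain of deformations and degenerations joins it to an abelian variety. We have not tried to optimize the bound on $g$, and we do not determine the first dimension in which connectedness fails. In Corollary~\ref{cor:many} we show that such pairs are plentiful.

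\begin{theorem*}
There is a constant $c>0$ such that, for all large $g$ and all $d\ge 1$, the stack $\AP_{g,d}$ has at least $2^{2^{cg}}$ isolated points.
\end{theorem*}

Both results come from the following combinatorial statement, which is Theorem~\ref{thm:noflips}.

\begin{theorem*}
For every $g\ge2^{128}$ there is a $\ZZ^g$-periodic, unimodular, flag triangulation of $\RR^g$ that admits no bistellar flip.
\end{theorem*}

The closest earlier work is that of Santos, which concerns finite point sets and hence the toric, rather than the abelian, part of Alexeev's theory. He constructed a triangulation without flips in \cite{San00}, and lattice point sets with disconnected toric Hilbert schemes in \cite{San05}; see also the survey \cite{San06}. We take from these papers the idea of triangulating a product by means of locally acyclic orientations of the factors, and of preventing flips by using orientations in which no edge can be reversed. Flips of periodic triangulations were studied by Dutour Sikiri\'c--Garber \cite{DG20}, who used them to find $950$ periodic triangulations in dimension $5$. Our passage from flips to deformations is modeled on the local study of the toric Hilbert scheme by Maclagan--Thomas \cite{MT02} and Peeva--Stillman \cite{PS02}; compare also the work of Altmann--Christophersen \cite{AC10} on Stanley--Reisner schemes.

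The periodic problem has two difficulties of its own. First, all vertices are translates of one another, so the orientation of an edge can depend only on its direction. Second, there is no boundary. A face of a polytope is a subcomplex of every triangulation of that polytope, whereas any wall of a periodic triangulation might be pierced by a flip. We handle the first difficulty with an explicit configuration in $\ZZ^{18}$. For the second we introduce \emph{free} orientations, in which every positive edge is the long side of one oriented triangle and a short side of another. A product formed with free orientations has no new flips, and it loses those flips of the factors whose two sides have opposite signs. We find a triangulation with so many free orientations that repeated products remove all of its flips.

\subsection{Organization of the paper}
Section~\ref{sec:background} sets up the language of periodic triangulations and recalls what we need about stable semiabelic pairs. In Section~\ref{sec:free} we construct free orientations (Theorem~\ref{thm:free}), and in Section~\ref{sec:noflips} we use them to remove flips (Theorem~\ref{thm:noflips}). In Section~\ref{sec:rigid} we prove that a triangulation without flips defines a rigid pair (Theorem~\ref{thm:rigid}). The consequences for $\AP_{g,d}$ are drawn in Section~\ref{sec:applications}. Section~\ref{sec:appendix} is an appendix with a cohomology computation used in Section~\ref{sec:rigid}.

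\subsection{Conventions}
The ground field $k$ is algebraically closed, of any characteristic. A \emph{lattice} $\Lambda$ is a free abelian group of finite positive rank. We identify a subset of the coordinates of $\ZZ^n$ with its indicator vector. For a subset $N$ of a lattice we write $\pm N$ for $N\cup(-N)$.

A \emph{triangulation of $\Lambda$} always means a face-to-face triangulation of $\Lambda\otimes\RR$ with vertex set $\Lambda$ that is
\begin{enumerate}
\item \emph{periodic}: invariant under translation by $\Lambda$;
\item \emph{unimodular}: the vertices of each maximal simplex form an affine basis of $\Lambda$;
\item \emph{flag}: every set of pairwise adjacent vertices spans a simplex.
\end{enumerate}
Its \emph{rank} is the rank of $\Lambda$.

\section{Background}\label{sec:background}

\subsection{Edges and flips}
Let $\Delta$ be a triangulation of $\Lambda$. By an \emph{edge} we mean a vector $\mu-\lambda$ with $\lambda$ and $\mu$ adjacent. The edges form a finite set $E=E(\Delta)$ with $E=-E$, and we put $\Eb=E\cup\{0\}$. Since $\Delta$ is flag, it is determined by $E$.

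\begin{lemma}\label{lem:parity}
If $u,v\in\Lambda$ are nonzero, then $u+v$ and $u-v$ do not both lie in $\Eb$.
\end{lemma}

\begin{proof}
Otherwise the segments $[0,u+v]$ and $[u,v]$, one of which may be a point, would be simplices of $\Delta$ with the same midpoint. They would then coincide, which forces $u=0$ or $v=0$.
\end{proof}

\begin{definition}
A \emph{triangle} is a pair $\{u,v\}$ of edges whose sum is an edge. The \emph{link} of an edge $e$ is $\lk(e)=\{w\in E: e-w\in E\}$. A triangle $\{u,v\}$ is a \emph{flip} if $w-u$ and $w-v$ are edges for every $w\in\lk(u+v)\setminus\{u,v\}$.
\end{definition}

Thus a flip is a parallelogram $0,u,u+v,v$ in which the diagonal $[0,u+v]$ can be exchanged for $[u,v]$.

By unimodularity, for $n\geq 1$ every element of $\Lambda$ is in a unique way a sum of $n$ vertices of one simplex, with repetitions allowed. In particular, for $p,q\in\Lambda$ there is a unique unordered pair $a,b$ with $a-b\in\Eb$ and $a+b=p+q$. We will use the absence of flips in the following form.

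\begin{lemma}\label{lem:witness}
Suppose that $\Delta$ has rank at least $2$ and has no flips. Let $p+q=a+b$ with $p-q\notin\Eb$ and $a-b\in\Eb$. Then there is a vertex $r\ne q$ such that $a,b,r$ lie in one simplex and $r-p\notin\Eb$.
\end{lemma}

\begin{proof}
Translate so that $a=0$. Then $p,q\notin\{0,b\}$. If $p\notin\Eb$ take $r=0$, and if $q=b-p\notin\Eb$ take $r=b$. So assume that $p$ and $q$ are edges.

If $b=0$, choose an edge $w\neq\pm p$. By Lemma~\ref{lem:parity} one of $r=w$ and $r=-w$ works. If $b\ne0$, then $\{p,q\}$ is a triangle and not a flip, so some $w\in\lk(b)\setminus\{p,q\}$ has $w-p\notin\Eb$ or $w-q\notin\Eb$. Take $r=w$ in the first case and $r=b-w$ in the second.
\end{proof}

\begin{remark}
Such a triangulation has no bistellar flip in the usual sense of \cite{DRS10}, even if the flip is allowed to destroy periodicity. Indeed, one half of the circuit of a bistellar flip is a minimal non-face, hence a pair $\{p,q\}$. Unimodularity forces the affine relation to be $p+q=a+b$ as above, and the vertex $r$ of Lemma~\ref{lem:witness} violates the link condition.
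\end{remark}

\subsection{Orientations}
A \emph{sign function} on $\Delta$ is an odd map $o\colon\Eb\to\{-1,0,1\}$ such that
\[
o(u+v)=\max\{o(u),o(v)\}\quad\text{whenever } u,v,u+v\in\Eb \text{ and } o(u),o(v)\ge0 .
\]
The sign of a linear function is a sign function. So is the pullback of a sign function along a homomorphism that maps $\Eb(\Delta')$ to $\Eb(\Delta)$. If $o_1,\dots,o_r$ are sign functions, then so is $\lex(o_1,\dots,o_r)$, whose value at $e$ is the first nonzero $o_i(e)$, or $0$ if there is none.

An \emph{orientation} is a sign function that vanishes on no edge. Equivalently, it is an odd map $E\to\{\pm1\}$ such that no three positive edges add up to zero. This is a translation-invariant locally acyclic orientation in the sense of \cite{San05}, and it totally orders the vertices of each simplex. We write $N(o)=\{e\in\Eb: o(e)\ge0\}$.

\begin{definition}
Let $o$ be an orientation. A positive edge $e$ is \emph{minimal} if it is not a sum of two positive edges. It is \emph{maximal} if there is no positive edge $w$ with $e+w\in E$. We call $o$ \emph{free} if it has no minimal and no maximal edge. We say that $o$ \emph{splits} a triangle $\{u,v\}$ if $o(u)\ne o(v)$.
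\end{definition}

An orientation given by a linear function is never free. A triangulation that has a free orientation has rank at least $2$.

\subsection{Staircase products}
Let $o_i$ be an orientation of a triangulation $\Delta_i$ of $\Lambda_i$, for $i=1,2$. A product of two simplices with ordered vertices has a unimodular \emph{staircase} triangulation, whose simplices are the chains of the product order; see \cite[Section~6.2]{DRS10}. These agree on common faces, so they form a triangulation of $\Lambda_1\times\Lambda_2$. It is flag, because pairwise adjacent vertices project to a simplex in each factor and form a chain. We call it the \emph{staircase product} $(\Delta_1,o_1)\times(\Delta_2,o_2)$. For this triangulation
\begin{equation}\label{eq:product}
\Eb=\pm\bigl(N(o_1)\times N(o_2)\bigr).
\end{equation}
We regard sign functions of the factors as sign functions of the product, by pullback. Then $N(\lex(o_1,o_2))=N(o_1)\times N(o_2)$. Iterating with this orientation gives a staircase product of any number of factors, with $\Eb=\pm(N(o_1)\times\dots\times N(o_r))$.

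\begin{lemma}\label{lem:lift}
Let $e=(e_1,e_2)\in\Eb$, and suppose that $w_1$ and $e_1-w_1$ lie in $\Eb(\Delta_1)$. Then there is $w_2\in\{0,e_2\}$ such that $w=(w_1,w_2)$ and $e-w$ lie in $\Eb$. The same holds with the factors exchanged.
\end{lemma}

\begin{proof}
We may assume that $e\in N(o_1)\times N(o_2)$. If $w_1\in N(o_1)$, take $w_2=e_2$. Otherwise $e_1-w_1\in N(o_1)$, and we take $w_2=0$.
\end{proof}

A \emph{tower} is a triangulation of $\ZZ^n$ obtained from copies of $\ZZ$ by repeated staircase products, with any orientations. By \eqref{eq:product}, the edges of a tower lie in $\{-1,0,1\}^n$ and include the standard basis. The simplest tower is the \emph{Kuhn triangulation} $K_n$, for which $\Eb=\pm\{0,1\}^n$.

\subsection{Stable semiabelic pairs}\label{sec:pairs}
A \emph{stable semiabelic pair} over $k$ consists of a connected seminormal projective variety $P$, an action on $P$ of a semiabelian variety $G$ of the same dimension, and an effective ample Cartier divisor $\Theta$. One requires that there be finitely many orbits, that all stabilizers be connected, reduced and contained in the toric part of $G$, and that $\Theta$ contain no orbit. The \emph{degree} is $h^0(\OO(\Theta))$. A family of pairs consists of a semiabelian scheme acting on a flat proper scheme with a relative Cartier divisor, such that the geometric fibers are stable semiabelic pairs \cite[Section~1.1]{Ale02}.

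We recall the pair attached to a triangulation $\Delta$ of a lattice $\Lambda$ of rank $g$ and to a sublattice $Y\subseteq\Lambda$ of index $d$; the construction goes back to Mumford \cite{Mum72}. For a simplex $\delta$, let $\mathbb P_\delta$ be the projective space with one coordinate $x_\lambda$ for each vertex $\lambda$ of $\delta$. Gluing these along coordinate subspaces gives the Stanley--Reisner scheme $\Pt$ of $\Delta$, with its line bundle $L=\OO(1)$. It is covered by the affine open sets $U_\lambda=\{x_\lambda\ne0\}$, and since $\Delta$ is flag,
\begin{equation}\label{eq:chart}
\OO(U_\lambda)=k[z_\mu:\mu-\lambda\in E]\big/(z_pz_q: p-q\notin\Eb),\qquad z_\mu=x_\mu/x_\lambda .
\end{equation}
The torus $T=\Hom(\Lambda,\mathbb G_m)$ acts on $\Pt$ so that $x_\mu/x_\lambda$ has weight $\mu-\lambda$. The only functions of weight zero on $U_\lambda$ are the constants. The lattice $Y$ acts on $(\Pt,L)$ by automorphisms $\tau_y$ with $\tau_y^*x_\lambda=x_{\lambda+y}$. This action is free, it commutes with $T$ on $\Pt$, and it preserves the locally finite sum $\theta=\sum_\lambda x_\lambda$. The quotient $P=\Pt/Y$ is projective, and $\theta$ descends to an ample divisor $\Theta$ on $P$. We write $\mathcal P(\Delta,Y)=(T,P,\Theta)$.

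\begin{fact}[{\cite[Sections~5.3--5.4 and Theorem~5.10.1]{Ale02}; see also \cite{Ale01}}]\label{fact}
The stable semiabelic pairs that have the numerical type of an abelian pair of dimension $g$ and degree $d$ form a proper Artin stack $\AP_{g,d}$ with finite stabilizers, which has a coarse moduli space. The pair $\mathcal P(\Delta,Y)$ is a point of this stack.
\end{fact}

\section{Free orientations}\label{sec:free}

The aim of this section is to construct a triangulation with a large supply of free orientations.

\begin{theorem}\label{thm:free}
For every $n\ge57$ there is a tower $X$ of rank $n$ with $2n$ free orientations $\omega_{t,\eta}$, indexed by a coordinate function $t$ and a sign $\eta=\pm1$, such that
\begin{enumerate}
\item $\omega_{t,\eta}(e)=\eta\, t(e)$ whenever $t(e)\ne0$;
\item every triangle of $X$ is split by some $\omega_{t,\eta}$.
\end{enumerate}
\end{theorem}

The proof has three steps. We first orient freely the edges of $K_{18}$ that lie in a certain linear subspace (Lemma~\ref{lem:seed}). We then extend this partial orientation, and also its opposite, to a tower that we call a block (Lemma~\ref{lem:block}). Finally we show that, in a product of three blocks, any orientation of one factor extends to a free orientation with the help of the other two (Proposition~\ref{prop:extend}).

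\begin{lemma}\label{lem:seed}
For $n\ge18$ there are a linear subspace $V\subseteq\RR^n$, with $Z=E(K_n)\cap V$ nonempty, and an odd map $\sigma\colon Z\to\{\pm1\}$ with the following properties.
\begin{enumerate}
\item No three elements of $Z$ of the same sign add up to zero.
\item For every $e\in Z$ and $\eta=\pm1$ there is $w\in Z$ with $\sigma(w)=\eta$, $e+w\in Z$ and $\sigma(e+w)=\sigma(e)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Give $18$ of the coordinates the names $a_\gamma^i$, $b_\gamma^i$ and $c_\gamma$, where $\gamma\in\ZZ/4$, $i=\pm1$ and $c_{\gamma+2}=c_\gamma$. For $z\in\RR^n$ put $h_\gamma=z(a_\gamma^{1})+z(a_\gamma^{-1})$. Let $V$ be the subspace on which the unnamed coordinates vanish and
\[
z(b_\gamma^{1})+z(b_\gamma^{-1})=h_{\gamma-1}+h_\gamma,\qquad z(c_\gamma)=h_\gamma+h_{\gamma+2}\qquad(\gamma\in\ZZ/4).
\]
Let $z\in V\cap\{0,1\}^n$ be nonzero. Then some $h_\gamma$ is nonzero, while $h_0+h_2\le1$ and $h_1+h_3\le1$. So either one or two consecutive $h_\gamma$ equal $1$, and the others vanish. Hence $Z$ consists of the vectors
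\begin{align*}
A_\gamma(i,j,l)&=\{a_\gamma^i,\ b_\gamma^j,\ b_{\gamma+1}^l,\ c_\gamma\},\\
B_\gamma(i,j,i',l')&=\{a_\gamma^i,\ b_\gamma^j,\ b_{\gamma+1}^{1},\ b_{\gamma+1}^{-1},\ a_{\gamma+1}^{i'},\ b_{\gamma+2}^{l'},\ c_0,\ c_1\}
\end{align*}
and their negatives, where $i,j,l,i',l'\in\{\pm1\}$. Define $\sigma$ by
\[
\sigma\bigl(A_\gamma(i,j,l)\bigr)=\sigma\bigl(B_\gamma(i,j,i',l')\bigr)=ij .
\]

A vanishing sum of three edges of $K_n$ expresses one set as a disjoint union of two others. Comparing cardinalities and the values of the $h_\gamma$, we see that the only such relations in $Z$ are
\begin{equation}\label{eq:relation}
B_\gamma(i,j,i',l')=A_\gamma(i,j,l)+A_{\gamma+1}(i',-l,l').
\end{equation}
The first two vectors in \eqref{eq:relation} have the same sign, which proves (1). The third has sign $-i'l$. For $e=A_\gamma(i,j,l)$, property (2) holds with $w=A_{\gamma+1}(i',-l,l')$ for a suitable $i'$. For $e=B_\gamma(i,j,i',l')$, it holds with $w=-A_{\gamma+1}(i',-l,l')$ for a suitable $l$. The remaining cases follow because $\sigma$ is odd.
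\end{proof}

\begin{lemma}\label{lem:block}
In every rank at least $19$ there is a tower $\mathcal B$, called a \emph{block}, with a sign function $\zeta$ and two orientations $\beta^+,\beta^-$ that have the following properties. Write $M=N(\beta^-)$.
\begin{enumerate}
\item If $\zeta(s)\ne0$, then $\beta^+(s)=\beta^-(s)=\zeta(s)$.
\item Every $\beta^+$-positive edge on which $\zeta$ vanishes is a sum of two such edges.
\item For every $s\in M$ there are $\beta^+$-positive edges $w,w'$ with $s-w\in M$ and $s+w'\in M$. If $\zeta(s)=0$, we can take $\zeta(w)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $K_n$, $V$, $Z$ and $\sigma$ from Lemma~\ref{lem:seed}. Choose a linear function $\xi$ that vanishes on $V$ and on no edge outside $V$. Let $o^\pm$ be equal to $\sgn\xi$ outside $Z$ and to $\pm\sigma$ on $Z$. Three $o^\pm$-positive edges with sum zero would all lie in $Z$, so $o^+$ and $o^-$ are orientations by Lemma~\ref{lem:seed}(1). Put $N=N(o^-)$.

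We claim that for each $s\in N$ there is an $o^+$-positive edge $v$ with $s-v\in N$, and with $v\in Z$ if $\xi(s)=0$. If $\xi(s)>0$, take $v=s$. If $s=0$, take any $v\in Z$ with $\sigma(v)=1$. In the remaining case $s\in Z$ and $\sigma(s)=-1$, and we take $v=-w$ for the vector $w$ given by Lemma~\ref{lem:seed}(2) with $e=s$ and $\eta=-1$.

Let $\mathcal B=(\ZZ,\sgn)\times(K_n,-o^-)$, and let $t_0$ be its first coordinate. Define
\[
\zeta=\lex(t_0,\sgn\xi),\qquad\beta^\pm=\lex(t_0,o^\pm).
\]
Then (1) is clear. The edges on which $\zeta$ vanishes form the set $\{0\}\times Z$, so (2) follows from Lemma~\ref{lem:seed}(2) with $\eta=-1$. By \eqref{eq:product},
\[
M=\bigl(\{0\}\times N\bigr)\cup\bigl(\{1\}\times(-N)\bigr).
\]
Let $s\in N$, and let $v$ be as in the claim. For the element $(0,s)$ of $M$, property (3) holds with $w=(0,v)$ and $w'=(1,-s)$. For the element $(1,-s)$, it holds with $w=(1,-s)$ and $w'=(0,v)$.
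\end{proof}

Exchanging $w$ and $w'$ shows that the first assertion of (3) also holds for $-M$.

Now let $X$ be the staircase product of three blocks $\mathcal B_1,\mathcal B_2,\mathcal B_3$, each oriented by $\beta^-$. Thus
\begin{equation}\label{eq:X}
\Eb(X)=\pm(M_1\times M_2\times M_3),
\end{equation}
and this description does not depend on the order of the factors.

\begin{proposition}\label{prop:extend}
For every orientation $\alpha$ of $\mathcal B_1$, the orientation
\[
\omega(s_1,s_2,s_3)=\lex\bigl(\alpha(s_1),\ \zeta(s_2),\ \beta^+(s_3),\ \beta^+(s_2)\bigr)
\]
of $X$ is free.
\end{proposition}

\begin{proof}
Let $e=(s_1,s_2,s_3)$ be an $\omega$-positive edge, and let $\kappa=\pm1$ be such that $e\in\kappa(M_1\times M_2\times M_3)$.

Suppose first that $s_1\ne0$ or $\zeta(s_2)\ne0$. By Lemma~\ref{lem:block}(3) there are $\beta^+$-positive edges $w,w'$ of $\mathcal B_3$ such that $s_3-w$ and $s_3+w'$ lie in $\kappa M_3$. Then $e-(0,0,w)$ and $e+(0,0,w')$ are edges of $X$. They are positive because their first two components are those of $e$. The edges $(0,0,w)$ and $(0,0,w')$ are positive as well, so $e$ is neither minimal nor maximal.

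From now on suppose that $s_1=0$ and $\zeta(s_2)=0$. Let $f=(f_1,0,0)$, where $f_1$ is an $\alpha$-positive edge. By \eqref{eq:X}, one of $f+e$ and $f-e$ is an edge. In the first case $f$ shows that $e$ is not maximal. In the second case the positive edge $f-e$ does.

It remains to write $e$ as a sum of two positive edges. There are three cases.
\begin{itemize}
\item Suppose that $\zeta(s_3)\ne0$. Then $\beta^-(s_3)=\beta^+(s_3)=1$, so $\kappa=1$. Lemma~\ref{lem:block}(3) gives a $\beta^+$-positive edge $w$ with $\zeta(w)=0$ and $s_2-w\in M_2$. Since $\zeta(s_2-w)=0$, both terms of $e=(0,s_2-w,s_3)+(0,w,0)$ are positive edges.
\item Suppose that $\zeta(s_3)=0$ and $s_3\ne0$. Decompose $s_3$ by Lemma~\ref{lem:block}(2), and lift the decomposition to $(s_2,s_3)$ by Lemma~\ref{lem:lift}. The $\mathcal B_2$-components of the two summands are $0$ and $s_2$, on which $\zeta$ vanishes. So both summands are positive.
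\item Suppose that $s_3=0$. Decompose $s_2$ by Lemma~\ref{lem:block}(2).\qedhere
\end{itemize}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:free}]
Choose three blocks whose ranks add up to $n$, and form $X$. Given a coordinate $t$, renumber the blocks so that $t$ belongs to the first one, in a way that does not depend on $\eta$. Let $\omega_{t,\eta}$ be the orientation that Proposition~\ref{prop:extend} attaches to $\alpha=\lex(\eta t,\beta^+)$. It is free and it satisfies (1). Moreover, $\omega_{t,1}$ and $\omega_{t,-1}$ agree on the edges where $t$ vanishes.

Let $\{u,v\}$ be a triangle, and choose $t$ with $t(u)\ne0$. Since $|t(u+v)|\le1$, either $t(v)=-t(u)$ or $t(v)=0$. In the first case $\omega_{t,1}$ splits the triangle. In the second case $\omega_{t,1}$ and $\omega_{t,-1}$ agree on $v$ and differ on $u$, so one of them splits it.
\end{proof}

\section{Triangulations without flips}\label{sec:noflips}

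In this section we prove the main combinatorial result.

\begin{theorem}\label{thm:noflips}
For every $g\ge2^{128}$ there is a tower of rank $g$ with no flips. It can be chosen to have a free orientation $o$ and a coordinate $t$ such that $o(e)=t(e)$ whenever $t(e)\neq0$.
\end{theorem}

We will multiply copies of the towers $X$ along a binary tree, and use one of the orientations $\omega_{t,\eta}$ at each level. For this we need to know how free orientations and flips behave in a product. In the next two lemmas $\Delta=(\Delta_1,o_1)\times(\Delta_2,o_2)$, both factors have rank at least $2$, and subscripts denote components.

\begin{lemma}\label{lem:lex}
If $\alpha_i$ is a free orientation of $\Delta_i$ for $i=1,2$, then $\lex(\alpha_1,\alpha_2)$ is a free orientation of $\Delta$.
\end{lemma}

\begin{proof}
We must write each positive edge $e$ both as a sum and as a difference of two positive edges. If $e_1\neq0$, write $e_1$ in these two ways using $\alpha_1$, and lift by Lemma~\ref{lem:lift}. If $e_1=0$, write $e_2$ in these two ways using $\alpha_2$.
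\end{proof}

\begin{lemma}\label{lem:flips}
Let $\{u,v\}$ be a flip of $\Delta$.
\begin{enumerate}
\item If one of $o_1,o_2$ is free, then $\{u_i,v_i\}$ is a flip of $\Delta_i$ for some $i$.
\item If both are free, then for this $i$ we have $o_i(u_i)=o_i(v_i)$, and the other components of $u$ and $v$ vanish.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $e=u+v$. Changing all signs if necessary, we assume that $e\in N(o_1)\times N(o_2)$. We begin by observing that, for $i=1,2$,
\begin{equation}\label{eq:project}
\text{if } w_i,\ e_i-w_i\in E(\Delta_i)\text{ and } w_i\notin\{u_i,v_i\},\text{ then } w_i-u_i,\ w_i-v_i\in E(\Delta_i).
\end{equation}
Indeed, by Lemma~\ref{lem:lift} the vector $w_i$ lifts to an element of $\lk(e)\setminus\{u,v\}$, and this element is adjacent to $u$ and $v$.

Suppose that $e_i=0$ and $u_i\ne0$. Applying \eqref{eq:project} to an edge $w_i\ne\pm u_i$, we find that $w_i-u_i$ and $w_i+u_i$ are both edges, contrary to Lemma~\ref{lem:parity}. So for each $i$, either one of $u_i,v_i$ is zero or $\{u_i,v_i\}$ is a triangle. In the latter case it is a flip, by \eqref{eq:project}.

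To prove (1), we must exclude the possibility that one of $u_i,v_i$ is zero for both values of $i$. Up to exchanging $u$ and $v$, this means that $u=(e_1,0)$ and $v=(0,e_2)$, with $e_1$ and $e_2$ positive. Say that $o_1$ is free, and write $e_1=w_1+w_1'$ with $w_1$ and $w_1'$ positive. Then $w=(w_1,e_2)$ lies in $\lk(e)\setminus\{u,v\}$, but $w-u=(-w_1',e_2)$ is not an edge by \eqref{eq:product}. This contradiction proves (1).

For (2) we may assume that $i=1$. Since $e_1$ is positive, we may also assume that $u_1$ is positive. By Lemma~\ref{lem:parity} we have $u_1-v_1\notin\Eb(\Delta_1)$, so no vector with first component $u_1$ is equal or adjacent to $v$. As $\{u,v\}$ is a flip, $u$ is therefore the only element of $\lk(e)$ with first component $u_1$.

Suppose that $v_1$ is negative. Since $o_2$ has no maximal edge, there is a positive edge $y$ of $\Delta_2$ such that $e_2+y$ is an edge; if $e_2=0$, any positive edge will do. By \eqref{eq:product}, both $(u_1,e_2)$ and $(u_1,e_2+y)$ lie in $\lk(e)$, a contradiction. So $v_1$ is positive. Then both $(u_1,0)$ and $(u_1,e_2)$ lie in $\lk(e)$. Both must equal $u$, whence $u_2=e_2=v_2=0$.
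\end{proof}

\begin{definition}
For $m\geq0$, a triangulation has \emph{depth at most $m$} if it has a free orientation, and if there is a list of $m$ free orientations such that each flip is split by one of them.
\end{definition}

Repetitions in the list are allowed, so depth at most $m$ implies depth at most $m+1$. A triangulation of depth at most $0$ has no flips.

\begin{proposition}\label{prop:depth}
If $\Delta_1$ and $\Delta_2$ have depth at most $m$, with $m\geq1$, then some staircase product of $\Delta_1$ and $\Delta_2$ has depth at most $m-1$.
\end{proposition}

\begin{proof}
Let $\alpha_i^1,\dots,\alpha_i^m$ be the list for $\Delta_i$, and put $\Delta=(\Delta_1,\alpha_1^m)\times(\Delta_2,\alpha_2^m)$. The orientations $\alpha^j=\lex(\alpha_1^j,\alpha_2^j)$ of $\Delta$ are free by Lemma~\ref{lem:lex}. By Lemma~\ref{lem:flips}, a flip of $\Delta$ lies in one factor $\Delta_i$, where it is a flip not split by $\alpha_i^m$. It is then split by $\alpha_i^j$ for some $j<m$, and hence by $\alpha^j$.
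\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:noflips}]
By Theorem~\ref{thm:free} there are towers of ranks $57$ and $58$ of depth at most $116$. Every integer $n\ge 2^{12}>56\cdot57$ is a sum of copies of $57$ and $58$. So by Proposition~\ref{prop:depth} there is a tower of depth at most $116$ in every rank $n\geq2^{12}$.

If towers of depth at most $m\geq 1$ exist in all ranks $n\ge n_0$, then by the same proposition towers of depth at most $m-1$ exist in all ranks $n\ge2n_0$. After $116$ steps we obtain towers without flips in all ranks $g\geq 2^{128}$.

These towers are repeated staircase products of the towers $X$. Applying Lemma~\ref{lem:lex} repeatedly, with the orientation $\omega_{t,1}$ on the first factor, gives a free orientation $o$ as required.
\end{proof}

\section{Rigid pairs}\label{sec:rigid}

We now turn to geometry, with the notation of Section~\ref{sec:pairs}. Let $R=k[\eps]/(\eps^2)$.

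\begin{theorem}\label{thm:rigid}
Let $\Delta$ be a triangulation of rank at least $2$ with no flips, and let $Y\subseteq\Lambda$ have finite index. Then every deformation of the pair $\mathcal P(\Delta,Y)$ over $R$ is trivial.
\end{theorem}

As in \cite[Section~4]{Ale02}, we work on the infinite cover $\Pt$, where sections of the polarization can be decomposed into weights. We lift each coordinate $x_\lambda$ to a section of weight $\lambda$ (Lemma~\ref{lem:weights}). The absence of flips forces the lifts to satisfy the original quadratic equations (Lemma~\ref{lem:quadrics}), so the cover does not deform. The divisor then prevents the action of $Y$ from deforming.

Fix a deformation $(G_R,P_R,\Theta_R)$. Tori have no infinitesimal deformations \cite[Expos\'e~X]{SGA3}, so $G_R=T_R$. The \'etale $Y$-cover $\Pt\to P$ extends uniquely to an \'etale $Y$-cover $\Pt_R\to P_R$. By the infinitesimal lifting property of \'etale maps, the action of $T_R$ on $P_R$ lifts uniquely to $\Pt_R$ so as to extend the action of $T$ on $\Pt$. Uniqueness shows that the lift is an action and that it commutes with $Y$.

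Let $L_R$ and $\theta_R$ be the pullbacks to $\Pt_R$ of $\OO(\Theta_R)$ and of its canonical section. Then $Y$ acts on $L_R$ and fixes $\theta_R$. The open subschemes $U_{\lambda,R}\subset\Pt_R$ supported on the $U_\lambda$ are affine and $T_R$-invariant, and so are their finite intersections. Their coordinate rings are therefore $\Lambda$-graded. By flatness there are exact sequences
\begin{equation}\label{eq:flat}
0\longrightarrow L^n\xrightarrow{\ \eps\ }L_R^n\longrightarrow L^n\longrightarrow0 .
\end{equation}

\begin{lemma}\label{lem:weights}
There are generators $s_\lambda$ of $L_R$ over $U_{\lambda,R}$, lifting the $x_\lambda$, such that each $s_\mu/s_\lambda$ is homogeneous of weight $\mu-\lambda$.
\end{lemma}

\begin{proof}
Start with any lifts. Let $h_{\lambda\mu}$ be the component of weight $\mu-\lambda$ of $s_\mu/s_\lambda$. It lifts $x_\mu/x_\lambda$, so
\[
s_\mu/s_\lambda=h_{\lambda\mu}(1+\eps f_{\lambda\mu}),
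\]
where $f_{\lambda\mu}\in\OO(U_\lambda\cap U_\mu)$ has no component of weight zero. Separating weights in the cocycle identity shows that $(h_{\lambda\mu})$ is a multiplicative cocycle and that $(f_{\lambda\mu})$ is an additive one. By Lemma~\ref{lem:cohomology} we have $H^1(\Pt,\OO)=0$, so $f_{\lambda\mu}=f_\mu-f_\lambda$ for some $f_\lambda\in\OO(U_\lambda)$. Replace $s_\lambda$ by $(1-\eps f_\lambda)s_\lambda$.
\end{proof}

We say that a global section $s$ of $L_R^n$ has \emph{weight $m$} if $s/s_\lambda^n$ is homogeneous of weight $m-n\lambda$ for every $\lambda$. By Lemma~\ref{lem:weights}, every global section has a well-defined component of weight $m$, computed chart by chart. Since $H^1(\Pt,L)=0$ by Lemma~\ref{lem:cohomology}, the section $x_\lambda$ lifts to a global section of $L_R$. Let $X_\lambda$ be the component of weight $\lambda$ of such a lift. It still lifts $x_\lambda$.

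\begin{lemma}\label{lem:quadrics}
If $p-q\notin\Eb$, then $X_pX_q=0$.
\end{lemma}

\begin{proof}
The product $X_pX_q$ has weight $p+q$ and vanishes modulo $\eps$. Write $p+q=a+b$ with $a-b\in\Eb$. By \eqref{eq:flat} and Lemma~\ref{lem:cohomology},
\[
X_pX_q=\eps\,c\,x_ax_b\qquad\text{for some } c\in k .
\]
Let $r$ be the vertex given by Lemma~\ref{lem:witness}. Since $r-p\notin\Eb$, we have in the same way $X_pX_r=\eps\,c'x_{a'}x_{b'}$. Computing $X_pX_qX_r$ in two ways gives
\[
c\,x_rx_ax_b=c'\,x_qx_{a'}x_{b'}\qquad\text{in } H^0(\Pt,L^3).
\]
Restrict this identity to $\mathbb P_\delta$, where $\delta$ is the simplex spanned by $a,b,r$. The right side vanishes because $q\notin\{a,b,r\}$, while $x_rx_ax_b$ does not. Hence $c=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
By \eqref{eq:chart} and Lemma~\ref{lem:quadrics}, the rule $z_\mu\mapsto X_\mu/X_\lambda$ defines a graded homomorphism $\OO(U_\lambda)\otimes_k R\to\OO(U_{\lambda,R})$. It is the identity modulo $\eps$ and its target is flat over $R$, so it is an isomorphism. Lemma~\ref{lem:quadrics} also shows that $X_\mu$ vanishes on $U_{\lambda,R}$ when $\mu-\lambda\notin\Eb$, so these isomorphisms glue. We may therefore identify $(\Pt_R,L_R)$ with the trivial deformation of $(\Pt,L)$, compatibly with the action of $T_R$, and in such a way that $X_\lambda=x_\lambda$.

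By Lemma~\ref{lem:cohomology} we have $\theta_R=\sum_\lambda a_\lambda x_\lambda$ with $a_\lambda\in1+\eps k$. After replacing $X_\lambda$ by $a_\lambda X_\lambda$, we may assume that $\theta_R=\sum_\lambda x_\lambda$.

It remains to identify the action of $Y$. Let $\tau$ be the automorphism of $(\Pt_R,L_R)$ defined by $y\in Y$. On $U_{\lambda+y,R}$ we can write
\[
\tau^*x_\lambda=(1+\eps u_\lambda)\,x_{\lambda+y},\qquad u_\lambda\in\OO(U_{\lambda+y}).
\]
Since $\tau$ commutes with $T_R$, the function $\tau^*(x_\mu/x_\lambda)$ on $U_{\lambda+y,R}$ is homogeneous of weight $\mu-\lambda$, for every $\mu$. So $u_\mu-u_\lambda$ has weight zero on $U_{\lambda+y}\cap U_{\mu+y}$. The parts of nonzero weight of the $u_\lambda$ therefore glue to a global function on $\Pt$. Global functions are constant by Lemma~\ref{lem:cohomology}, so these parts vanish and $u_\lambda\in k$.

For any $\mu$, the expression $\tau^*x_\mu=\tau^*(x_\mu/x_\lambda)\,(1+\eps u_\lambda)\,x_{\lambda+y}$ on each chart now shows that $\tau^*x_\mu$ has weight $\mu+y$. By Lemma~\ref{lem:cohomology} it is a multiple of $x_{\mu+y}$, so $\tau^*x_\mu=(1+\eps u_\mu)x_{\mu+y}$ on all of $\Pt_R$. Finally, $\tau^*\theta_R=\theta_R$ gives $u_\mu=0$ for every $\mu$. Thus the action of $Y$ is also the trivial deformation, and the theorem follows by passing to the quotient.
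\end{proof}

\section{Applications}\label{sec:applications}

We now combine Theorems~\ref{thm:noflips} and~\ref{thm:rigid}, first to answer Alexeev's question and then to count isolated points.

\subsection{Disconnectedness}

\begin{corollary}\label{cor:disconnected}
If $\Delta$ is a triangulation of rank $g\geq2$ with no flips and $Y$ has index $d$, then $\mathcal P(\Delta,Y)$ is an open and closed point of $\AP_{g,d}$, at which the stack is smooth of dimension $0$. In particular, $\AP_{g,d}$ is disconnected for all $g\ge2^{128}$ and all $d\ge1$.
\end{corollary}

\begin{proof}
By Fact~\ref{fact} the stack is of finite type over $k$. By Theorem~\ref{thm:rigid} its tangent space at $\mathcal P(\Delta,Y)$ is zero, so the miniversal deformation ring of this point is $k$. The corresponding morphism $\Spec k\to\AP_{g,d}$ is therefore smooth, and its image is open. The image is also closed, because a $k$-point of the coarse moduli space is closed.

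For $g\ge2^{128}$ such a triangulation exists by Theorem~\ref{thm:noflips}. The complement of the point is nonempty, as it contains the abelian pairs.
\end{proof}

\subsection{The number of isolated points}
Lemma~\ref{lem:flips}(1) requires only one of the two orientations to be free. We get many triangulations without flips by varying the other.

\begin{lemma}\label{lem:count}
The Kuhn triangulation $K_\ell$ has at least $2^{2^{\ell-1}/\ell}$ orientations.
\end{lemma}

\begin{proof}
Let $\mathcal U$ be a family of subsets of $\{2,\dots,\ell\}$ that is closed under taking supersets. Declare a nonempty set $S\subseteq\{1,\dots,\ell\}$ to be positive if $1\notin S$ or $S\setminus\{1\}\in\mathcal U$, and negative otherwise. Suppose that two disjoint nonempty sets have the same sign. One of them omits $1$, so both are positive, and then so is their union. Hence this rule defines an orientation of $K_\ell$, and the orientation determines $\mathcal U$.

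Distinct collections of $\lfloor(\ell-1)/2\rfloor$-element subsets of $\{2,\dots,\ell\}$ generate distinct families $\mathcal U$, and there are at least $2^{\ell-1}/\ell$ subsets of that size.
\end{proof}

\begin{corollary}\label{cor:many}
Let $0<c<2^{-128}$. For all sufficiently large $g$ and all $d\ge1$, the stack $\AP_{g,d}$ has at least $2^{2^{cg}}$ isolated points.
\end{corollary}

\begin{proof}
Put $g_0=2^{128}$ and $\ell=\lfloor g/g_0\rfloor-1$. Take a tower of rank $g_0$ with $o$ and $t$ as in Theorem~\ref{thm:noflips}, and let $\Delta_1$ be the staircase product of $\ell$ copies of it, each oriented by $o$. By Lemma~\ref{lem:flips}(1) and induction, $\Delta_1$ has no flips. We have $\Eb(\Delta_1)=\pm N(o)^\ell$ and $t(N(o))=\{0,1\}$. So the $\ell$ copies of $t$ define a homomorphism $\pi$ that maps $\Eb(\Delta_1)$ onto $\Eb(K_\ell)$.

Since $g-\ell g_0\ge g_0$, Theorem~\ref{thm:noflips} also gives a tower $\Delta_2$ of rank $g-\ell g_0$ with no flips and with a free orientation $o_2$. For an orientation $\alpha$ of $K_\ell$, put
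\[
\Delta_\alpha=\bigl(\Delta_1,\ \lex(\alpha\circ\pi,o,\dots,o)\bigr)\times(\Delta_2,o_2).
\]
This is a tower of rank $g$, and it has no flips by Lemma~\ref{lem:flips}(1). By \eqref{eq:product}, its edge set determines the orientation used on $\Delta_1$, and hence $\alpha$.

Fix a sublattice $Y\subseteq\ZZ^g$ of index $d$. Each $\mathcal P(\Delta_\alpha,Y)$ is an isolated point by Corollary~\ref{cor:disconnected}. By \eqref{eq:chart}, the set $E(\Delta_\alpha)$ is the set of weights of $T$ on the cotangent space at any fixed point. So an isomorphism $\mathcal P(\Delta_\alpha,Y)\cong\mathcal P(\Delta_{\alpha'},Y)$ yields an element of $\GL_g(\ZZ)$ that carries $E(\Delta_\alpha)$ to $E(\Delta_{\alpha'})$. Both triangulations are towers, so this matrix has entries in $\{-1,0,1\}$. Each isomorphism class therefore contains at most $3^{g^2}$ of our pairs.

By Lemma~\ref{lem:count}, there are at least $3^{-g^2}\,2^{2^{\ell-1}/\ell}$ isolated points. This number exceeds $2^{2^{cg}}$ for large $g$.
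\end{proof}

\section{Appendix: Cohomology of the infinite cover}\label{sec:appendix}

We prove here the lemma used in Section~\ref{sec:rigid}. For finite complexes this computation is standard; see \cite[Section~2.5]{Ale02}. A \emph{face monomial} is a monomial $x_{\lambda_1}\cdots x_{\lambda_n}$ whose indices lie in one simplex of $\Delta$, and its weight is $\lambda_1+\dots+\lambda_n$.

\begin{lemma}\label{lem:cohomology}
We have $H^i(\Pt,L^n)=0$ for all $i>0$ and $n\ge0$, and $H^0(\Pt,\OO)=k$. For $n\ge1$, the space $H^0(\Pt,L^n)$ is the product of the lines spanned by the face monomials of degree $n$, and there is exactly one such monomial of each weight.
\end{lemma}

\begin{proof}
Let $\mathcal C_j$ be the locally finite sum of the sheaves $\OO_{\mathbb P_\delta}$ over the $j$-dimensional simplices $\delta$. Restriction to faces, with the signs of the simplicial boundary, gives a complex
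\begin{equation}\label{eq:resolution}
0\longrightarrow\OO_{\Pt}\longrightarrow\mathcal C_g\longrightarrow\mathcal C_{g-1}\longrightarrow\dots\longrightarrow\mathcal C_0\longrightarrow0,
\end{equation}
where the maximal simplices are oriented compatibly with $\Lambda\otimes\RR$.

For a simplex $\delta$, let $C_\bullet(\delta)$ be the chain complex over $k$ spanned by the simplices that contain $\delta$. It computes the local homology of $\RR^g$ at a relative interior point of $\delta$. So its homology is one-dimensional, lies in degree $g$, and is generated by the sum of the maximal simplices. Over $U_\lambda$, the complex $\mathcal C_\bullet$ is a direct sum of complexes $C_\bullet(\delta)$, with one summand for each nonzero monomial of \eqref{eq:chart}. Here $\delta$ is spanned by $\lambda$ and the indices of the monomial. Hence \eqref{eq:resolution} is exact.

For $n\ge0$, the sheaf $\mathcal C_j\otimes L^n$ is the pushforward of $\OO(n)$ under a finite morphism from a disjoint union of projective spaces, so it has no higher cohomology. Thus $H^i(\Pt,L^n)$ is the homology of $H^0(\mathcal C_\bullet\otimes L^n)$ in degree $g-i$.

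For $n=0$ this is the complex of locally finite chains of $\RR^g$, whose homology is $k$ in degree $g$ and zero in the other degrees. For $n\ge1$ it is the product, over the face monomials of degree $n$, of the complexes $C_\bullet(\delta)$ with $\delta$ the support of the monomial. This proves all the assertions except the last, which follows from unimodularity.
\end{proof}

\end{document}
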